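\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=2.9cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\CH}{CH}

\begin{document}

\title{Rational lines on cubic hypersurfaces in thirteen variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the finiteness of Tate--Shafarevich groups, we prove that every cubic form in at least $13$ variables over $\Q$, singular or not, vanishes on a rational projective line. The same holds over any number field not containing $\sqrt{-3}$. The number $13$ is best possible. The proof combines a theorem on quadratic points over local fields, a descent on the intermediate Jacobians of cyclic cubic threefolds, and a monodromy computation that controls the singularities.
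\end{abstract}

\maketitle

\section{Introduction}

A form of odd degree over a number field vanishes on a rational linear space of any prescribed dimension once it has enough variables. This was shown by Birch \cite{Bi}, but the number of variables really needed is known in very few cases. For points on cubic hypersurfaces over $\Q$ it is ten, by recent work of Bonolis, Browning, Glas and Wang \cite{BBGW}. The next case is that of lines. Here Wooley \cite{W} showed that $37$ variables suffice, and Brandes and Dietmann \cite{BD} obtained $31$ for non-singular forms over $\Q$. For arbitrary forms, Brandes, Dietmann and Leep \cite{BDL} reached $31$ over $\Q$ and $35$ over any number field. They observed that their method cannot go below $23$, and Browning, Chan and Rome \cite{BCR} have since attained $23$ for non-singular forms. In the other direction, at least $12$ variables are needed over $\Q$ by \cite[Theorem~1.4]{BD}.

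The question of the true bound is raised in \cite{BDL}. We answer it subject to a standard conjecture.

\begin{theorem}\label{main}
Let $K$ be a number field with $\sqrt{-3}\notin K$. Assume that $\Sha(A)[3^\infty]$ is finite for every abelian variety $A$ of dimension five over an extension of $K$ of degree at most four. Then every cubic form over $K$ in $n\ge 13$ variables vanishes on a $K$-rational projective line.
\end{theorem}

\begin{theorem}\label{sharp}
Over every number field $K$ there is a non-singular cubic form in $12$ variables that vanishes on no $K$-rational projective line.
\end{theorem}

Theorem~\ref{sharp} is unconditional. We have not been able to remove either hypothesis from Theorem~\ref{main}. What we prove unconditionally is that a form in $13$ variables without a line, over a field $K$ with $\sqrt{-3}\notin K$, would produce an abelian fivefold with $\Sha(A)[3^\infty]\cong\Q_3/\Z_3$. Even under Colliot-Th\'el\`ene's conjecture on the Brauer--Manin obstruction the true bound had not been identified; see the discussion in \cite[\S1]{BCR}.

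As in \cite{W,BDL}, we fix a rational point $\mathbf x$ on the hypersurface. The lines through $\mathbf x$ are parametrised by the intersection $Y$ of a quadric and a cubic in $n-2$ variables, and a point of $Y$ over a quadratic extension yields a rational line. In \cite{BDL} the extension is chosen to make the quadric contain a large linear space. For $n=13$ this space has affine dimension five, so the cubic need not be locally soluble on it. We therefore choose the extension to suit both equations, using the following result.

\begin{theorem}\label{local}
A quadratic form and a cubic form in $11$ variables over a finite extension $F$ of $\Q_p$ have a common non-trivial zero over an extension of $F$ of degree at most two.
\end{theorem}

The four-dimensional linear spaces on the quadric cut out cubic surfaces on $Y$. In place of the circle method we apply the next theorem to one of them. Throughout, $\omega$ is a primitive cube root of unity.

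\begin{theorem}\label{surface}
Let $k$ be a number field with $\omega\notin k$, and let $S$ be a smooth, everywhere locally soluble cubic surface over $k$. Suppose that the Galois group of the $27$ lines over $k(\omega)$ is $W(E_6)$. If $S(k)=\emptyset$, then there is an abelian fivefold $A$ over a quadratic extension of $k$ with $\Sha(A)[3^\infty]\cong\Q_3/\Z_3$.
\end{theorem}

The model for Theorem~\ref{surface} is Swinnerton-Dyer's work \cite{SD} on diagonal cubic surfaces, where the condition $\omega\notin k$ also appears. Selmer groups of twists are controlled in the manner of Mazur and Rubin \cite{MR} and Harpaz and Skorobogatov \cite{HS}, and the fivefolds are those studied by Allcock, Carlson and Toledo \cite{ACT}.

Singular forms need further work. Following \cite{BBGW}, we bound the singular locus by means of geometric invariant theory, and following \cite{BCR}, we move the linear space by Kleiman's theorem. This still allows $Y$ to be singular in codimension three, in which case all the cubic threefolds that linear spaces on the quadric cut out on $Y$ are singular. Section~\ref{geom} shows that the monodromy of the $27$ lines is nevertheless large enough.

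\section{Notation and preliminaries}

A \emph{vertex} of a cubic form $C$ is a vector $e$ with $C(w+te)=C(w)$ identically. The vertices form a linear space. If $e$ is a singular zero but not a vertex, then $C(w+te)=tq(w)+C(w)$ with a non-zero quadratic form $q$, and solving for $t$ gives a non-singular zero over the same field. By Chevalley's theorem, a cubic form over a finite field without non-singular zeros is therefore equivalent to a form in at most three variables.

In characteristic zero we write $C(X)=\Phi(X,X,X)$ with $\Phi$ symmetric and trilinear, and $H(z)$ for the bilinear form $\Phi(z,\cdot,\cdot)$. The form $C$ is \emph{unstable} if, in suitable coordinates over the algebraic closure, the variables can be given rational weights with sum zero so that every monomial of $C$ has positive weight. Otherwise it is \emph{semistable}. To prove instability it suffices to find weights with negative sum for which all monomials have non-negative weight. By Kempf \cite[Corollary~4.3]{Ke}, the coordinates for an unstable form can be chosen over the ground field. The following argument is of the kind used in \cite[\S3]{BBGW}.

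\begin{lemma}\label{strata}
Let $C$ be a semistable cubic form in $n$ variables. Let $Z$ be an irreducible locally closed cone of non-zero singular zeros of $C$, of affine dimension $t$, on which $H$ has constant rank $r$. Then $t\le n-r$ and $t\le 2r-3$. In particular $3t\le 2n-3$.
\end{lemma}

\begin{proof}
Let $z$ be a smooth point of $Z$, with tangent space $T$, and put $N=\ker H(z)$. Differentiating $\Phi(z,z,\cdot)=0$ gives $z\in T\subset N$, whence $t\le n-r$. Differentiating $\Phi(z,\nu,\cdot)=0$, where $\nu$ is a local section of the kernel bundle, gives $\Phi(T,N,N)=0$. Take a basis adapted to $\langle z\rangle\subset T\subset N$, and give the four successive groups of variables the weights $-2,-\frac12,0,1$. Every monomial of $C$ has non-negative weight, so $-2-\frac12(t-1)+r\ge0$.
\end{proof}

Let $E$ be the root lattice $E_6$ and $E^*$ its dual, and put $G=W(E_6)$. We identify $E$, up to sign, with the group of divisor classes of degree zero on a smooth cubic surface over an algebraically closed field. The $G$-module $M=E/3E^*$ is self-dual, of dimension five over $\F_3$.

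\begin{lemma}\label{module}
\begin{itemize}
\item[(a)] Every proper $G$-submodule of $E/3E$ lies in $3E^*/3E$. In particular $M$ is irreducible.
\item[(b)] The group $H^1(G,M)$ has order at most three.
\item[(c)] There are elements $g_5,g_8\in G$ of orders $5$ and $8$ whose characteristic polynomials on $M$ are $x^5-1$ and $(x+1)(x^4+1)$, respectively.
\end{itemize}
\end{lemma}

\begin{proof}
A vector outside $3E^*$ pairs non-trivially modulo $3$ with some root. A submodule containing that vector contains the root, and hence all roots. This proves (a). A cocycle is determined by its values at the six simple reflections, and each value is a multiple of the corresponding root. The coboundaries form a space of dimension five, so (b) follows. For (c), take Coxeter elements of the subsystems $A_4$ and $D_5$, and note that $G$ acts trivially on $3E^*/3E$.
\end{proof}

\section{Quadratic points over local fields}

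We prove Theorem~\ref{local} by minimising an invariant, as in Birch, Lewis and Murphy \cite{BLM}. Let $\cO$ be the ring of integers of $F$, with uniformiser $\pi$, valuation $v$ and residue field $\kappa$. Let $\kappa'$ be the quadratic extension of $\kappa$. A bar denotes reduction modulo $\pi$. A common zero of two forms is \emph{non-singular} if their gradients there are independent.

\begin{lemma}\label{multiple}
Let $Q$ be a quadratic form over $\kappa$ that is not a scalar multiple of a square. A quadratic form $q$ over $\kappa$ that vanishes at all non-singular $\kappa'$-zeros of $Q$ is a multiple of $Q$.
\end{lemma}

\begin{proof}
Over $\kappa'$ we can write $Q=y_1y_2+Q'(u)$. After subtracting a multiple of $Q$ and evaluating at the first two coordinate points, we have $q=y_1l_1(u)+y_2l_2(u)+q_0(u)$. Evaluating at $(1,-Q'(u),u)$ shows that $l_1+q_0-Q'l_2$ vanishes at all $\kappa'$-points. Its degree is less than $|\kappa'|$, so $l_1=q_0=0$. By symmetry $l_2=0$.
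\end{proof}

The congruence in the next proof is related to those used in \cite{DLR} for lines on cubic fourfolds.

\begin{lemma}\label{five}
Let $Q,C$ be forms of degrees two and three in five variables over $\kappa$. Suppose that they have no non-trivial common zero over $\kappa$ and no non-singular one over $\kappa'$. Then $C$ is congruent modulo $Q$ to a form in three variables.
\end{lemma}

\begin{proof}
The forms have no common factor, so they define a surface $Z$ with $H^1(Z,\cO_Z)=0$ and $\dim H^2(Z,\cO_Z)=1$. As $Z(\kappa)=\emptyset$, the trace formula \cite{Fu} shows that Frobenius acts bijectively on the latter group. Hence $H^1(Z,W\cO_Z)=0$, and $H^2(Z,W\cO_Z)$ is a cyclic module over the Witt vectors. By \cite[Theorem~1.1]{BBE}, Witt vector cohomology computes the part of rigid cohomology of slope less than one. With $N=|\kappa|$ we thus have
\[
|Z(\F_{N^j})|\equiv 1+\beta^j \pmod{N^j}
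\]
for some $p$-adic integer $\beta$. Taking $j=1$ gives $\beta=-1+N\gamma$ with $\gamma$ integral. Therefore $|Z(\kappa')|\equiv2(1-N\gamma)\not\equiv0\pmod{N^2}$.

So $Z$ has a pair of conjugate $\kappa'$-points, necessarily singular. The line joining them does not lie on $Q=0$, since it contains a $\kappa$-zero of $C$. We may therefore write $Q=yy^\sigma+Q'(u)$, where $\sigma$ generates $\Gal(\kappa'/\kappa)$ and $u$ consists of three variables over $\kappa$. Remove from $C$ all monomials divisible by $yy^\sigma$ by subtracting a multiple of $Q$. The two points being singular, we are left with
\[
C=yq(u)+y^\sigma q^\sigma(u)+c(u).
\]
Suppose that $q(u)\neq0$ for some $u\in\kappa^3$. For this $u$ the equation $C=0$ defines an affine line over $\kappa$, on which $Q$ is a polynomial of degree two. It has a root in $\kappa$ or a simple root in $\kappa'$, contrary to hypothesis. Thus $q=0$.
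\end{proof}

Call a pair $(Q,C)$ of forms of degrees two and three over $\cO$, in any number of variables, \emph{admissible} if it has no non-trivial common zero over any extension of degree at most two.

\begin{lemma}\label{lift}
Let $(Q,C)$ be admissible.
\begin{itemize}
\item[(a)] The forms $\bar Q,\bar C$ have no non-singular common zero over $\kappa'$.
\item[(b)] If one of $\bar Q,\bar C$ is non-singular at a common $\kappa$-zero, then the restriction of the other to that hypersurface vanishes there to order at least three.
\item[(c)] If $\bar Q=\epsilon z^2\neq0$, then $\bar C|_{z=0}$ has no non-singular $\kappa$-zero, and so is a form in at most three variables.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is Hensel's lemma. For (b), parametrise the first hypersurface near the point by power series over $\cO$. If the reduction of the second form has order one or two, the same holds along some $\kappa$-rational direction. The Weierstrass preparation theorem, applied along a lift of that direction, gives a zero of degree at most two. Part (c) follows from (b).
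\end{proof}

Suppose now that Theorem~\ref{local} fails, so that there is an admissible pair in $11$ variables. Since $F$ has finitely many quadratic extensions, admissibility is an open condition by compactness. We may thus assume that the discriminant $\Delta(Q,C)$ of the complete intersection is non-zero. This polynomial is unchanged by $C\mapsto C+lQ$ for linear $l$. By \cite{Ben}, its degrees in $Q$ and $C$ are
\[
3\sum_{j=0}^9(j+1)2^{9-j}=6108\quad\text{and}\quad 2\sum_{j=0}^9(j+1)2^j=18434,
\]
so it has weight $(2\cdot6108+3\cdot18434)/11=6138$ under $\mathrm{GL}_{11}$.

A \emph{move of type $(s,a,b)$} replaces $(Q,C)$ by an integral pair $(\pi^{-a}Q\circ g,\ \pi^{-b}(C+lQ)\circ g)$ with $v(\det g)=s$. It preserves admissibility and changes $v(\Delta)$ by $6138s-6108a-18434b$. We need the following values.
\[
\begin{array}{c|ccccc}
(s,a,b)&(0,1,0)&(3,0,1)&(4,1,1)&(4,2,1)&(7,2,2)\\ \hline
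\text{change}&-6108&-20&10&-6098&-6118
\end{array}
\]
Call a pair \emph{reducible} if some move lowers $v(\Delta)$ by at least $20$. This is the case if $\bar Q=0$, or if some $\bar C+\bar l\bar Q$ vanishes on a subspace of codimension at most three. In the next two lemmas $(Q,C)$ is an admissible pair in $11$ variables with $\Delta\ne0$.

\begin{lemma}\label{nonsquare}
If $\bar Q$ is not a scalar multiple of a square, then $(Q,C)$ is reducible.
\end{lemma}

\begin{proof}
Suppose first that $\bar Q$ is non-singular at some common $\kappa$-zero. Taking this as the first coordinate point, and modifying $C$ by a multiple of $Q$, we have
\[
\bar Q=y_1y_2+Q'(u),\qquad \bar C=y_1^2l_0(u)+y_1q_0(u)+c(y_2,u).
\]
Lemma~\ref{lift}(b) gives $l_0=q_0=0$. We claim that every $\kappa$-zero $e$ of $c$ is a vertex. On the chart $y_2=1$ the variables $u$ are coordinates on the quadric. So if $y_2(e)\ne0$, the claim is Lemma~\ref{lift}(b). If $y_2(e)=0$, write $c(w+te)=t^2l(w)+tq(w)+c(w)$. If $l\neq0$, choose $w$ over $\kappa$ with $l(w)y_2(w)\neq0$. The roots in $t$ then contradict Lemma~\ref{lift}(a) or (b). If $l=0$ and $q\neq0$, choose $w$ over $\kappa'$ with $q(w)y_2(w)\ne0$ to contradict (a). This proves the claim. By Chevalley's theorem $c$ is a form in at most three variables, and the pair is reducible.

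We may now assume that $\bar Q$ is singular at every common $\kappa$-zero $e$. Write $\bar C(w+te)=t^2l(w)+tq(w)+\bar C(w)$. If $l\neq0$, then Lemma~\ref{lift}(b) gives $\bar Q=lm$, where $m$ must be independent of $l$. A vector $w$ over $\kappa$ with $l(w)=1$ and $m(w)=0$ leads to a contradiction as before. So $l=0$, and $q$ is a multiple of $\bar Q$ by Lemmas~\ref{lift}(a) and~\ref{multiple}. It follows that the common $\kappa$-zeros form a subspace, and that after modifying $C$ by a multiple of $Q$ we have
\[
Q=Q_0(x)+\pi Q_1(x,w),\qquad C=C_0(x)+\pi C_1(x,w),
\]
where $\bar Q_0,\bar C_0$ have no non-trivial common $\kappa$-zero. By Chevalley's theorem $x$ consists of at most five variables. If there are at most three, the pair is reducible, and Lemma~\ref{five} gives the same conclusion if there are five. So suppose that there are four.

Choose $e\in\cO^4$ with $Q_0(e)$ a unit, and restrict to $x=\tau e$. The pair
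\[
\big(Q,\ \pi^{-1}(C-C_0(e)Q_0(e)^{-1}\tau Q)\big)
\]
is admissible in the variables $\tau,w$. By Lemma~\ref{lift}(c), the form $\bar C_1(0,w)$ vanishes on a subspace $U\subset\kappa^7$ of codimension three. If $\bar Q_1(0,w)$ also vanishes on $U$, there is a move of type $(7,2,2)$.

Otherwise choose $w_0\in\cO^7$ reducing into $U$ such that $\eta=Q_1(0,w_0)$ is a unit, and restrict the original pair to $w=\pi^{-1}\tau w_0$. Since $\pi\mid C_1(0,w_0)$, we obtain
\[
Q=\pi^{-1}\eta\tau^2+Q_0(x)+R_2,\qquad C=\pi^{-1}\eta\tau^2m(x,\tau)+C_0(x)+R_3,
\]
where $m$ is an integral linear form and $R_2,R_3$ lie in the ideal $(\pi,\tau)$ of $\cO[x,\tau]$. Thus $(\pi Q,\ C-mQ)$ is admissible. By Lemma~\ref{lift}(c), $\bar C_0-\bar m(x,0)\bar Q_0$ is a form in at most three variables, so the original pair is reducible.
\end{proof}

If $\bar Q$ is a non-zero multiple of a square, then by Lemma~\ref{lift}(c) we may modify $C$ by a multiple of $Q$ and write
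\begin{equation}\label{shape}
Q=\epsilon z^2+\pi Q_1(z,x,w),\qquad C=c(x)+zq(x,w)+\pi C_1(z,x,w).
\end{equation}
Here $\epsilon$ is a unit, $x$ consists of three variables and $w$ of seven. Put $Q^*=\bar Q_1(0,0,w)$ and $q^*=\bar q(0,w)$. Replacing $z,x$ by $\pi z,\pi x$ gives a move of type $(4,1,1)$ to a pair $(Q',C')$ with
\begin{equation}\label{next}
\bar Q'=Q^*(w),\qquad \bar C'=\bar C_1(0,0,w)+zq^*(w).
\end{equation}

\begin{lemma}\label{square}
If the pair \eqref{shape} is not reducible, then $Q^*$ and $q^*$ are non-zero and proportional.
\end{lemma}

\begin{proof}
If $q^*=0$, then $\bar C$ vanishes on $x=0$. If $Q^*=0$, there is a move of type $(4,2,1)$. So both forms are non-zero. If $Q^*$ is not a multiple of a square, the assertion follows from \eqref{next} and Lemmas~\ref{lift}(a) and~\ref{multiple}.

If $Q^*$ is a multiple of $y^2$, then Lemma~\ref{lift}(c) applied to \eqref{next} gives $q^*=ym$ with $m$ linear. Suppose that $y,m$ are independent, and take them among the variables $w$. In \eqref{shape} put $y=1$ and set all variables other than $y,z,m$ to zero. Then $Q=\epsilon z^2+\pi A$ and $C=zm+\pi B$, where $A,B\in\cO[z,m]$ and $A(0,0)$ is a unit. We have $AC-BQ=z(mA-\epsilon zB)$. Solve $mA=\epsilon zB$ for $m\in z\cO[[z]]$ and substitute into $Q$. The preparation theorem yields a common zero of degree at most two, a contradiction.
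\end{proof}

To complete the proof of Theorem~\ref{local}, choose an admissible pair with $v(\Delta)$ minimal. It is not reducible, so it has the shape \eqref{shape}. Passing to $(Q',C')$ raises $v(\Delta)$ by only $10$, so $(Q',C')$ is not reducible either. It can therefore also be put in the shape \eqref{shape}, and Lemma~\ref{square} applies to both pairs.

By that lemma and \eqref{next}, $\bar C'$ is congruent modulo $\bar Q'$ to a form not involving $z$. So the basis vector $e_z$ belonging to $z$ may be taken in the seven-dimensional space of the new pair, and the new form $q^*$ vanishes at $e_z$. However, $Q'(e_z)\equiv\epsilon\pi\pmod{\pi^2}$, so the new form $Q^*$ does not vanish at $e_z$. This contradicts Lemma~\ref{square}. \qed

\section{Cubic surfaces and cubic twists}

In this section we prove Theorem~\ref{surface}. We use the theorem of Alexeev and Schreieder \cite[Theorem~1.2]{AS}, which completes work of Coray and Voisin: a cubic surface with a point over an extension of degree prime to three has a rational point.

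Let $S$ be given by $f=0$. For $d\in k^\times$ let $T_d\subset\PP^4$ be the smooth cubic threefold $f+dt^3=0$. Let $J_d$ and $P_d$ be the Albanese variety and the Albanese torsor of its surface of lines. We recall some standard facts (see \cite{CG}, \cite[Chapter~5]{Hu} and, for fields of definition, \cite{Ach}). The variety $J_d$ has dimension five, is principally polarised over $k$, and is a model of the intermediate Jacobian. The surface of lines embeds into $P_d$. Over an algebraically closed field, this embedding identifies the classes of degree $e$ in $\CH_1(T_d)$ with the points of the $e$-th multiple $P_d^{(e)}$ of $P_d$, compatibly with field automorphisms over $k$.

\begin{lemma}\label{descent}
If $P_d(k)\neq\emptyset$, then $S(k)\neq\emptyset$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the projective moduli space of semistable sheaves of rank two on $T_d$ with $c_1=0$, $c_2=2$ and $c_3=0$. By Druel \cite{Dr} (see also \cite{Bea}), the second Chern class defines a birational morphism $\mathcal M\to P_d^{(2)}$, and the points of $\mathcal M$ that are not stable are represented by sums of the ideal sheaves of two lines. The morphism commutes with $\operatorname{Aut}(\C/k)$, so it is defined over $k$. As $P_d^{(2)}(k)\ne\emptyset$, the Lang--Nishimura lemma gives a point of $\mathcal M(k)$.

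If this point is not stable, then $T_d$ contains a line over an extension of degree at most two, and that line meets $S=T_d\cap\{t=0\}$. If it is stable, the obstruction in $\operatorname{Br}k$ to descending the sheaf is killed by the rank. The sheaf is then defined over an extension of degree prime to three, and its second Chern class cuts out a zero-cycle of degree two on $S$. In either case \cite{AS} applies.
\end{proof}

The group $\mu_3$ acts on $T_d$ through the variable $t$, and $T_d$ is the twist of $T_1$ by the class of $d$. The quotient is $\PP^3$, so a generator $\sigma$ satisfies $1+\sigma+\sigma^2=0$ on $J_d$. Thus $J_d^{\mu_3}=\ker(1-\sigma)$ is a subgroup of $J_d[3]$ of order $3^5$, and as a Galois module it does not depend on $d$. Pushing cycles forward from $S$ gives a Galois-equivariant map $E\to J_d^{\mu_3}$. It is non-zero, because distinct lines have distinct classes. By Lemma~\ref{module}(a) it induces an isomorphism $M\cong J_d^{\mu_3}$; compare \cite{ACT}.

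The fixed scheme $P_d^{\mu_3}$ contains the $27$ lines of $S$, so it is a torsor under $M$. Its class $\alpha\in H^1(k,M)$ does not depend on $d$, maps to $[P_d]\in H^1(k,J_d)$, and is inflated from $G$.

Let $k_1$ be obtained by adjoining $\omega$ to the field of definition of the lines, so that $\Gal(k_1/k)=G\times\{\pm1\}$. The element $(g,\pm1)$ acts on $M$ as $g$, and on the Cartier dual $M^D\cong M\otimes\mu_3$ as $\pm g$. Since $(1,-1)$ fixes $M$ and moves $\omega$, the Weil pairing vanishes on $M$. Hence $J_d'=J_d/M$ is principally polarised, and multiplication by three factors into dual isogenies
\[
J_d\xrightarrow{\ \psi\ }J_d'\xrightarrow{\ \psi'\ }J_d,\qquad \ker\psi=M,\quad\ker\psi'=(J_d')^{\mu_3}\cong M^D.
\]
For a place $v$ let $W_v(d)\subset H^1(k_v,M)$ be the image of $J_d'(k_v)$. It depends only on the class of $d$ in $k_v^\times/k_v^{\times3}$. By local duality its annihilator $W_v(d)^\perp\subset H^1(k_v,M^D)$ is the image of $J_d(k_v)$.

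Let $\Sigma$ be a finite set of primes containing those above $3$, those of bad reduction for $J_1$, and those ramified in $k_1$. Archimedean places play no role, as $|M|$ is odd. For $v\in\Sigma$ choose $p\in S(k_v)$ on none of the lines. Over an extension of $k_v$ of degree at most two there is a tangent direction $u$ at $p$ with $f(sp+tu)=f(u)t^3$ and $f(u)\neq0$. With $d_v=-f(u)$, the threefold $T_{d_v}$ contains the line $\{(sp+tu,t)\}$.

We now replace $k$ by a quadratic extension whose completions contain these local extensions and which is ramified at some prime outside $\Sigma$, and we replace $\Sigma$ by the primes above it. The group $\Gal(k_1/k)$ is unchanged, and $S$ still has no rational point. We have arranged that $\alpha$ lies in $W_v(d_v)$ for all $v\in\Sigma$. By Lemma~\ref{descent} we have $\alpha\neq0$, so Lemma~\ref{module}(b) and the action of $(1,-1)$ give
\begin{equation}\label{H1}
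H^1(k_1/k,M)=\langle\alpha\rangle,\qquad H^1(k_1/k,M^D)=0.
\end{equation}

Say that a prime $\fq\notin\Sigma$ is of type I, II or III if its Frobenius class in $k_1$ is that of $(g_8,-1)$, $(g_5,-1)$ or $(g_8,1)$, respectively.

\begin{lemma}\label{conditions}
Let $\fq\notin\Sigma$.
\begin{itemize}
\item[(a)] If $3\mid v_\fq(d)$, or if $\fq$ is of type III, then $W_\fq(d)$ is the unramified subgroup.
\item[(b)] If $v_\fq(d)=1$ and $\fq$ is of type I, then $W_\fq(d)^\perp=0$.
\item[(c)] If $v_\fq(d)=1$ and $\fq$ is of type II, then $W_\fq(d)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
If $3\mid v_\fq(d)$, then $J_d$ has good reduction. For type III neither $M$ nor $M^D$ has non-zero invariants over $k_\fq$, so $H^1(k_\fq,M)=0$. If $v_\fq(d)=1$, inertia acts on the $3$-torsion through $\mu_3$, whence
\[
J_d(k_\fq)[3]=H^0(k_\fq,M),\qquad J_d'(k_\fq)[3]=H^0(k_\fq,M^D).
\]
By Lemma~\ref{module}(c) the first group vanishes for type I and the second for type II. As $\fq\nmid3$, the corresponding group of points is $3$-divisible.
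\end{proof}

\begin{lemma}\label{selmer}
There is $d\in k^\times$ with $\Sel_\psi(J_d)=\langle\alpha\rangle$ and $\Sel_{\psi'}(J_d')=0$.
\end{lemma}

\begin{proof}
Impose the conditions $W_v(d_v)$ for $v\in\Sigma$ and the unramified conditions elsewhere. Let $\Sel\subset H^1(k,M)$ be the resulting Selmer group, and $\Sel^*\subset H^1(k,M^D)$ the dual one. Both are finite, and $\alpha\in\Sel$. We change the conditions one prime at a time.

Let $N$ be $M$ or $M^D$, and let $\beta\in H^1(k,N)$ be non-zero over $k_1$. Then $\beta$ maps $\Gal(\bar k/k_1)$ onto $N$, by irreducibility. So if $\gamma\in\Gal(k_1/k)$ has a non-zero fixed vector in $N$, some lift $\tilde\gamma$ satisfies $\beta(\tilde\gamma)\notin(\gamma-1)N$. Chebotarev's theorem then gives infinitely many primes with Frobenius class $\gamma$ at which $\beta$ is non-zero.

If $0\neq\beta\in\Sel^*$, then by \eqref{H1} there is a new prime $\fq$ of type I at which $\beta$ is non-zero. Replace the condition at $\fq$ by all of $H^1(k_\fq,M)$. This makes $\Sel^*$ strictly smaller and keeps $\alpha$ in $\Sel$. After finitely many steps $\Sel^*=0$.

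If now $\beta\in\Sel\setminus\langle\alpha\rangle$, there is likewise a new prime $\fq$ of type II at which $\beta$ is non-zero. The class $\alpha$ vanishes at $\fq$, since $g_5$ has order prime to three. Replace the unramified condition at $\fq$, which has order three, by zero. This divides $|\Sel|$ by three. By the Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW} it also divides $|\Sel|/|\Sel^*|$ by three, so $\Sel^*$ remains zero. After finitely many steps $\Sel=\langle\alpha\rangle$.

It remains to realise these conditions by a twist. Let $\Sigma'$ consist of $\Sigma$ and the primes chosen above. Pick $d_0\in k^\times$ in the class of $d_v$ for $v\in\Sigma$ and of valuation one at the other primes of $\Sigma'$. Let $\mathfrak m$ be a modulus with support $\Sigma'$ such that elements congruent to $1$ modulo $\mathfrak m$ are cubes at all primes of $\Sigma'$. Since $G\times\{\pm1\}$ has no quotient of order three, every cyclic cubic extension of $k$ has infinitely many inert primes of type III. Such primes therefore generate the ray class group of $\mathfrak m$ modulo cubes. So there is $a\equiv1\pmod{\mathfrak m}$ such that, outside $\Sigma'$ and the primes of type III, all valuations of $d=d_0/a$ are divisible by three. By Lemma~\ref{conditions} this $d$ has the required properties.
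\end{proof}

For this $d$ the group $\Sha(J_d)[3]$ is generated by $[P_d]$, which is non-zero by Lemma~\ref{descent}. Thus $\Sha(J_d)[3^\infty]$ is either finite, cyclic and non-zero, or isomorphic to $\Q_3/\Z_3$. In the first case the Cassels--Tate pairing attached to the principal polarisation would be non-degenerate and antisymmetric \cite{Fl} on a non-zero cyclic group of odd order, which is impossible. This proves Theorem~\ref{surface}. \qed

\section{The lines through a general point}\label{geom}

In this section we work over $\C$. Let $C$ be a semistable cubic form in $13$ variables, and let $X\subset\PP^{12}$ be its zero locus. By Lemma~\ref{strata} we have $\dim\Sing X\le6$, and $X$ is integral and not a cone. We assume that the Gauss map of $X$ is generically finite. Its general fibre is a linear space \cite[Chapter~I]{Zak}, and hence a single point.

Let $\mathbf x\in X$ be general. Choose coordinates such that $\mathbf x=(1,0,\dots,0)$ and the tangent hyperplane is $X_1=0$. Then
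\begin{equation}\label{tangent}
C(X_0,0,y)=X_0Q(y)+c(y),
\end{equation}
where $Q$ is a non-singular quadratic form in $11$ variables. The lines through $\mathbf x$ correspond to the points of $Y=\{Q=c=0\}\subset\PP^{10}$. We regard $Y$ as a hypersurface in the nine-dimensional quadric. By the \emph{rank} of a singular point we mean the rank of the quadratic part of a local equation.

\begin{lemma}\label{Y}
\begin{itemize}
\item[(a)] We have $\dim\Sing Y\le5$. In particular $Y$ is integral.
\item[(b)] Every singular point has positive rank, and those of rank less than three form a set of dimension at most four.
\item[(c)] There is no linear space of affine dimension nine on which $Q$ divides $c$.
\end{itemize}
\end{lemma}

\begin{proof}
If $y\in\Sing Y$, then $\nabla c(y)=\lambda\nabla Q(y)$ for some $\lambda$, and $z=(-\lambda,0,y)$ is a singular point of the section \eqref{tangent}. No smooth point of $X$ other than $\mathbf x$ has tangent hyperplane $X_1=0$, so $z\in\Sing X$. Stratify $\Sing X$ by the rank $r$ of $H$, and let $t$ denote the affine dimension of a stratum. As $X$ is not a cone, a general tangent hyperplane contains no stratum. So each stratum contributes a set of dimension at most $t-2$ to $\Sing Y$, and (a) follows.

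The rank of $y$ is the rank of $H(z)$ on the common kernel of the linear forms $\xi=\Phi(\mathbf x,\mathbf x,\cdot)$ and $\Phi(\mathbf x,z,\cdot)$. It is always at least $r-4$. It is at least $r-2$ if $\xi$ is not in the image of $H(z)$, for then $H(z)$ has rank $r$ on $\ker\xi$. Over a given stratum, the pairs $([z],\xi')$ with $\xi'$ in the image of $H(z)$ form a variety of dimension $t-1+r$. By Lemma~\ref{strata} this is at most $12$, and at most $8$ if $r\le4$. As $\mathbf x$ varies, $\xi$ fills out a variety of dimension $12$. Thus $\xi$ lies in the image of $H(z)$ for only finitely many $[z]$, all with $r\ge5$. Finally, Lemma~\ref{strata} shows that strata with $r\le2$ have $t=1$ and contribute nothing, while strata with $t=7$ have $r\ge5$. This proves (b).

If $c=lQ$ on a space of dimension nine, then $C$ vanishes on the graph $X_0=-l$ over it. Giving weight $-1$ to nine variables along this graph and weight $2$ to the other four contradicts semistability.
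\end{proof}

Let $\cG$ be the variety of four-dimensional vector spaces on which $Q$ vanishes. It is projective, homogeneous under $\mathrm{SO}(Q)$, simply connected and of Picard rank one. For $V\in\cG$ put $S_V=Y\cap\PP(V)$. By Lemma~\ref{Y}(a) and Kleiman's transversality theorem \cite{Kl}, the cubic surface $S_V$ is smooth for $V$ outside a divisor $\mathcal B\subset\cG$. Let $\Gamma\subset G$ be the monodromy group of the $27$ lines over $\cG\setminus\mathcal B$.

\begin{lemma}\label{reflections}
The group $\Gamma$ is trivial or is the Weyl group of an irreducible root subsystem of $E_6$.
\end{lemma}

\begin{proof}
Let $V_5$ be a general five-dimensional space on which $Q$ vanishes, and put $T=Y\cap\PP(V_5)$. By Kleiman's theorem the cubic threefold $T$ has finitely many singular points. They are smooth points of five-dimensional components of $\Sing Y$, of rank at least three on $Y$.

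At such a point $y$ the quadratic part of the local equation is a form on $y^\perp/y$ whose radical has dimension five or six. By Kleiman's theorem again, a general maximal isotropic subspace of $y^\perp/y$ is transverse to this radical. The spaces $V_5$ form a variety of dimension $15$, and those through $y$ one of dimension $10$. Counting dimensions, we see that for general $V_5$ the transversality holds at every singular point of $T$. So these points have rank at least three on $T$, and are therefore of type $A_j$ for various $j$.

A general pencil of hyperplanes in $V_5$ is a general translate of a fixed curve in $\cG$. It therefore meets every component of $\mathcal B$, and does so transversally. As $\cG$ is simply connected, $\Gamma$ is generated by the conjugates of the local monodromies of this pencil. These are of two kinds.

First, there are the hyperplanes tangent to $T$ at a smooth point. They give reflections, which we call \emph{tangential}. These are conjugate in $\Gamma$, because the dual variety of $T$ is irreducible. Secondly, there is a hyperplane through each singular point $p$. The corresponding section has a node at $p$ and no other singularity. In local analytic coordinates $T$ is given by
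\[
x_1^2+x_2^2+x_3^2+w^{j+1}=0,
\]
and the monodromy is the $(j+1)$-th power of the reflection $s_p$ attached to the node. It is trivial for odd $j$. We claim that $s_p$ is conjugate to a tangential reflection when $j$ is even.

Let $H_0$ be the hyperplane through $p$ tangent to $x_3=0$. Near $p$, a hyperplane $H$ close to $H_0$ is a graph $x_3=h(x_1,x_2,w,H)$. For fixed $w$ and $H$, the function $x_1^2+x_2^2+h^2$ has a unique critical point near the origin. There $x_i=-h\,\partial_ih$, so the critical value is $\phi^2$, where $\phi$ is a unit times $h(0,0,w,H)$. By the Morse lemma with parameters, $T\cap H$ has the local equation
\[
x_1^2+x_2^2+g(w,H)=0,\qquad g=w^{j+1}+\phi(w,H)^2 .
\]
Since $\phi(w,H_0)=O(w^2)$ and $j$ is even, $g(w,H_0)$ has finite order $m\ge3$. The vanishing cycles near $p$ form a root system $A_{m-1}$, on which loops near $H_0$ act through their permutations of the $m$ small roots of $g(\cdot,H)$.

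The functions $w$ and $\phi$ are part of a system of local coordinates in $(w,H)$, and $j+1$ is odd. So the germ $g=0$ is irreducible, and the group of these permutations is transitive. It is generated by transpositions, coming from the two kinds of hyperplanes above, and so it is the full symmetric group. At least one of the transpositions is tangential. Otherwise the only branching would be along the smooth divisor of hyperplanes through $p$, and the group would have order at most two. The vanishing cycle of $s_p$ belongs to $A_{m-1}$, on whose roots the symmetric group is transitive, so the claim follows.

Thus $\Gamma$ is generated by reflections that are conjugate in $\Gamma$, and the lemma follows.
\end{proof}

\begin{lemma}\label{noline}
The group $\Gamma$ fixes none of the $27$ lines.
\end{lemma}

\begin{proof}
Otherwise there is a line $\ell(V)\subset S_V$ depending rationally on $V$. Let $U$ be a general three-dimensional space on which $Q$ vanishes. The spaces $V\supset U$ form a quadric threefold, and $V\mapsto\ell(V)\cap\PP(U)$ is a rational map from it to the smooth cubic curve $Y\cap\PP(U)$. This map is constant, with value $y(U)$, say. The closure $\mathcal D$ of the set of pairs $(y(U),U)$ is an irreducible divisor in the variety of all pairs $(y,U)$ with $y\in Y\cap\PP(U)$.

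Suppose that $\mathcal D$ dominates $Y$. Its fibre over a general point $y$ is a divisor in the variety of all $U\ni y$, which has Picard rank one. So every $V\ni y$ contains some $U$ with $(y,U)\in\mathcal D$. Hence the irreducible variety of triples $(y,U,V)$ with $(y,U)\in\mathcal D$ and $U\subset V$ dominates the variety of pairs $(y,V)$ with $y\in S_V$. But $y\in\ell(V)$ for a general triple, which is absurd.

So $\mathcal D$ is the inverse image of an irreducible divisor $D\subset Y$, and $D$ meets a general plane $\PP(U)$ in exactly one point. On the quadric, $D$ therefore has the class of a linear section of codimension two. It has degree two and dimension seven, so it spans a $\PP^8$, in which it is defined by $Q$. Thus $Q$ divides $c$ on this $\PP^8$, contrary to Lemma~\ref{Y}(c).
\end{proof}

Up to conjugacy, the irreducible subsystems of $E_6$ are $A_1,\dots,A_5,D_4,D_5$ and $E_6$. All but $A_5$ and $E_6$ lie in $D_5$, whose Weyl group is the stabiliser of a line. We conclude that
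\begin{equation}\label{dichotomy}
\Gamma=W(E_6)\quad\text{or}\quad\Gamma=W(A_5).
\end{equation}

\section{Proof of the main result}

We first select a suitable cubic surface. In the next lemma $c$ is a cubic form in $11$ variables over a number field $k$. The variety $\cG$ parametrises either all four-dimensional subspaces, or those on which a given non-singular quadratic form of Witt index five vanishes. We write $S_V$ for the surface $c|_V=0$, assume that it is smooth for general $V$, and again denote the geometric monodromy group by $\Gamma$.

\begin{lemma}\label{select}
Suppose that for every finite place $v$ there is $V\in\cG(k_v)$ such that $S_V$ has a smooth $k_v$-point. Then there is $V\in\cG(k)$ such that $S_V$ is smooth and everywhere locally soluble. If $\Gamma=W(E_6)$, we can also arrange that the Galois group of its lines over $k(\omega)$ is $W(E_6)$.
\end{lemma}

\begin{proof}
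Let $\mathcal R\subset\cG$ be the closed set where $c|_V$ is zero or geometrically reducible. The spaces $V$ containing a fixed smooth plane cubic form a complete subvariety of positive dimension that misses $\mathcal R$. As $\cG$ has Picard rank one, $\mathcal R$ has codimension at least two. Let $\mathbb A^N\subset\cG$ be an open Bruhat cell. By the Lang--Weil estimate and Hensel's lemma there is a finite set $\Sigma$ of primes such that $S_V(k_v)\ne\emptyset$ whenever $v\notin\Sigma$ and $V\in\mathbb A^N(\cO_v)$ does not reduce into $\mathcal R$. For $v\in\Sigma$, the implicit function theorem gives a non-empty open subset of $\mathbb A^N(k_v)$ on which $S_V$ is smooth and soluble.

If $\Gamma=W(E_6)$, then for each conjugacy class we add to $\Sigma$ a large prime split in $k(\omega)$. There we require $S_V$ to have good reduction with that Frobenius class, as we may by Chebotarev's theorem over finite fields. No proper subgroup of a finite group meets every conjugacy class, so this forces the stated Galois group.

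We may assume that the linear coordinates and $\Sigma$ were chosen so that $\mathcal R\cap\mathbb A^N$ is finite over $\mathbb A^{N-1}$ away from $\Sigma$, with fibres smaller than the residue fields. By strong approximation, choose the first $N-1$ coordinates of $V$ to be integral outside $\Sigma$, close to the prescribed values on $\Sigma$, and outside the image of $\mathcal R$. They reduce into that image at only finitely many primes. Now choose the last coordinate by strong approximation, avoiding $\mathcal R$ at those primes. Solubility at the archimedean places is automatic.
\end{proof}

From now on $K$ satisfies the hypotheses of Theorem~\ref{main}. For $K=\Q$ the following lemma holds unconditionally by \cite{BBGW}.

\begin{lemma}\label{point}
Every cubic form in $11$ variables over $K$ has a non-trivial zero.
\end{lemma}

\begin{proof}
If the form is unstable, then in Kempf's coordinates it vanishes at the basis vector of least weight. If it is semistable, it has no non-zero vertex, so by Lewis \cite{Le} it has a non-singular zero over every completion. By Lemma~\ref{strata} its singular locus has projective dimension at most five, so its section by a general $\PP^4$ is smooth. The hyperplane sections of a smooth cubic threefold have monodromy group $W(E_6)$, as their vanishing cycles generate $E$. Now apply Lemma~\ref{select} and Theorem~\ref{surface}.
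\end{proof}

We turn to Theorem~\ref{main}, where we may take $n=13$. Suppose first that $C$ is unstable, with weights $w_1\le\dots\le w_{13}$ in coordinates over $K$. If $w_2\le0$, then $C$ vanishes on the span of the first two basis vectors. If $w_2>0$, then $X_1X_{13}^2$ is the only monomial involving $X_1$ that can have positive weight. In that case the first basis vector and a zero of $C(0,X_2,\dots,X_{12},0)$, supplied by Lemma~\ref{point}, span the required line.

Suppose next that $C$ is semistable. The hypersurface $X$ is geometrically integral and not a cone, and it has a rational point by Lemma~\ref{point}. Hence $X(K)$ is Zariski dense \cite[Proposition~1.3]{CTS}, and we may choose a general point $\mathbf x\in X(K)$. If the Gauss map is not generically finite, the closure of its fibre through $\mathbf x$ is a $K$-rational linear space of positive dimension on $X$, and we are done. Otherwise Section~\ref{geom} applies, with $Q$, $c$ and $Y$ defined over $K$.

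We choose a quadratic extension as in the proof of \cite[Theorem~3]{BDL}, but with different local conditions. At all but finitely many places $Q$ has Witt index five and, by the Lang--Weil estimate, $Y$ has a smooth point. At each remaining finite place $v$, Theorem~\ref{local} gives a quadratic field extension $L_v$ of $K_v$ with $Y(L_v)\ne\emptyset$. Every quadratic extension of a local field splits its quaternion algebra, so $Q$ has Witt index five over $L_v$. Let $L\neq K(\omega)$ be a totally imaginary quadratic extension of $K$ with these completions. Then $\omega\notin L$, and $Q$ has Witt index five over $L$ by the Hasse--Minkowski theorem.

We check that $Y$ has a smooth point over each $L_v$. At a singular $L_v$-point we can write
\[
Q=y_1y_2+Q'(u),\qquad c\equiv y_1q(u)+c'(y_2,u)\pmod Q,
\]
where $Q'$ is non-singular and isotropic, and $q\neq0$ by Lemma~\ref{Y}(b). If $q$ is not a multiple of $Q'$, choose $u$ with $Q'(u)=0$ and $q(u)\neq0$, put $y_2=0$ and solve for $y_1$. This gives a smooth point. If $q$ is a multiple of $Q'$, the point is a node with isotropic tangent cone, and the implicit function theorem on the blow-up gives smooth points nearby.

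A general $V\in\cG$ through a smooth point of $Y$ meets $Y$ transversally there. So Lemma~\ref{select} applies over $L$, and gives a smooth, everywhere locally soluble surface $S_V\subset Y$. We now use \eqref{dichotomy}. If $\Gamma=W(E_6)$, then $S_V(L)\neq\emptyset$ by Theorem~\ref{surface} and our hypothesis. If $\Gamma=W(A_5)$, the Galois group of the lines normalises $W(A_5)$, and so preserves the associated double-six. Over an extension of degree at most two, $S_V$ is then a blow-up of a Severi--Brauer surface, and hence satisfies the Hasse principle. It follows again that $S_V(L)\ne\emptyset$.

We have found a line on $X$ through $\mathbf x$ that is defined over $L$. We finish as in \cite[Lemma~2.2]{W}. If the line is not defined over $K$, then together with its conjugate it spans a $K$-rational plane. Either this plane lies on $X$, or it meets $X$ in a third line, which is $K$-rational. \qed

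\section{Sharpness}

We prove Theorem~\ref{sharp}. Fix a prime $\mathfrak p$ of $K$, with valuation $v$, and an integer $\pi$ of $K$ with $v(\pi)=1$. Let $N$ be an integral ternary cubic form with no non-trivial zero modulo $\mathfrak p$. Consider the form in $12$ variables
\[
C=N(\mathbf x_0)+\pi N(\mathbf x_1)+\pi^2N(\mathbf x_2)+y_1^2y_2+y_2^2y_3+\pi y_3^2y_1.
\]
Give the six groups of variables $\mathbf x_0,\mathbf x_1,\mathbf x_2,y_1,y_2,y_3$ the weights $0,\frac13,\frac23,\frac19,-\frac29,\frac49$. The weight of each of the six terms is then the exponent of $\pi$ in front of it. For a non-zero $u\in K_{\mathfrak p}^{12}$, let $\nu(u)$ be the least value, over all coordinates, of valuation plus weight. The weights are distinct modulo $1$, so this minimum is attained in exactly one group, which we say \emph{leads} $u$.

If $\mathbf x_i$ leads $u$, then $\pi^iN(\mathbf x_i)$ has valuation $3\nu(u)$ and all other terms have larger valuation, so $C(u)\neq0$. Suppose now that $C$ vanishes on a two-dimensional space over $K_{\mathfrak p}$. Take a non-zero vector $u$ in it, led by $y_i$ say, and a non-zero vector $u'$ in it with $y_i(u')=0$. Then $u'$ is led by some $y_j$ with $j\neq i$. After interchanging the vectors if necessary, we have $j\equiv i+1\pmod3$. In the coefficient of $s^2t$ in $C(su+tu')$, the term containing $y_i(u)^2y_j(u')$ has valuation $2\nu(u)+\nu(u')$, and every other term has larger valuation. So this coefficient is non-zero, a contradiction.

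Since the Grassmannian over $K_{\mathfrak p}$ is compact, no form sufficiently close to $C$ in the $\mathfrak p$-adic topology vanishes on a $K_{\mathfrak p}$-line. Among these forms there are non-singular ones with coefficients in $K$. \qed

\medskip
Theorem~\ref{local} is sharp as well. The first three terms of $C$ form an anisotropic cubic over $K_{\mathfrak p}$, and an anisotropic cubic stays anisotropic over quadratic extensions. Together with the square of a tenth variable, it gives a pair with no common zero of degree at most two.

\end{document}
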